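\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\numberwithin{equation}{section}
\def\P{\mathbb P}\def\E{\mathbb E}\def\Z{\mathbb Z}\def\R{\mathbb R}
\def\e{\varepsilon}\def\m{\mathfrak m}\def\p{\mathsf p}
\def\sA{\mathsf A}\def\sB{\mathsf B}\def\sV{\mathsf V}\def\sP{\mathsf P}
\def\cT{\mathcal T}\def\cC{\mathcal C}\def\cR{\mathcal R}\def\cU{\mathcal U}\def\cG{\mathcal G}
\def\one{\mathbf 1}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\ath}{artanh}\DeclareMathOperator{\Ai}{Ai}

\begin{document}
\title[Decay exponents in TASEP]{Temporal Correlation of Local Observables in TASEP: All Decay Exponents via the KP Flows}
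\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the totally asymmetric simple exclusion process at density $1/2$, the particle description of exponential last passage percolation, and ask how fast a local observable forgets the initial condition. We prove that every non-constant local observable has a decay exponent, that it equals $k/3$ for a positive integer $k$, and that $k/3$ occurs with multiplicity $p(k+1)-p(k)$, where $p(n)$ is the number of partitions of $n$. For every initial condition with a continuous KPZ scaling limit of at most linear growth, the leading term is obtained by applying an explicit polynomial in the KP flows to the distribution function of the KPZ fixed point. As consequences, we confirm the $t^{-4/3}$ decay of the current correlation predicted by Ferrari and Spohn, and we find the exact $t^{-2/3}$ relaxation of all local observables from flat data.
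\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Growth models in the Kardar--Parisi--Zhang (KPZ) class forget their past at polynomial rates. For the height, the exponents were predicted by Ferrari and Spohn \cite{FS16}. The droplet case was settled in \cite{BG,FO}. The flat case was settled by Basu, Ganguly and Zhang \cite{BGZ}, who proved that line-to-point passage times in exponential last passage percolation (LPP) satisfy $\Cov(X_r,X_n)=(r/n)^{4/3+o(1)}n^{2/3}$ when $n\to\infty$ and then $r/n\to0$.

Each of these results finds the exponent of one chosen observable. Behind them lies a more basic question: \emph{which exponents can occur, and for which observables?} In the language of critical phenomena, this asks for the scaling dimensions of all local operators. We answer it for the model of \cite{BGZ}, in its particle description.

\subsection{Model Definition and Main Results}
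The totally asymmetric simple exclusion process (TASEP) is the Markov process $\eta_t\in\{0,1\}^\Z$ in which each particle jumps one step to the right at rate one, provided the target is empty. Let $P_t$ be its semigroup and $\nu_\rho$ the invariant Bernoulli measure of density $\rho$, and put $\nu=\nu_{1/2}$. A function $g$ is \emph{local} if it depends on finitely many sites. We write $\bar g(\rho)=\int g\,d\nu_\rho$.

A \emph{height function} is a map $h:\Z\to\Z$ with increments $\pm1$ and $h(x)\equiv x$ mod $2$. It encodes a configuration through $h(x)-h(x-1)=1-2\eta(x)$, and each local minimum rises by $2$ at rate one. We normalize $h_0(0)=0$. The time at which $h_t(0)$ reaches $2n$ is a last passage time, and for alternating initial data it is the line-to-point time above.

\begin{maintheorem}\label{t:main}
For every non-constant local function $g$ there is an integer $k(g)\ge1$ such that $t^{2k(g)/3}\Var_\nu(P_tg)$ converges to a finite positive limit. Let $\cG_k$ consist of the constants and the $g$ with $k(g)\ge k$. Then
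$$\dim\cG_k/\cG_{k+1}=p(k+1)-p(k)\qquad(=1,1,2,2,4,4,7,\dots).$$
Moreover, $\cG_2=\{g:\bar g'(\tfrac12)=0\}$ and $\cG_3=\{g:\bar g'(\tfrac12)=\bar g''(\tfrac12)=0\}$.
\end{maintheorem}

This follows from an upper and a lower bound, both of which concern deterministic initial data. Throughout, $\e=(t/2)^{-1/3}$. The rescaled initial height is $f^t_\eta(X)=-\e h_0(2\e^{-2}X)$, interpolated linearly. For a function $f$ put
$$K(f)=\max\Big\{1,\ \sup_X\frac{f(X)}{1+|X|}\Big\},$$
and let $\mathcal X$ be the set of continuous $f$ with $f(0)=0$ and $K(f)<\infty$. A sequence $\eta^t$, $t\to\infty$, \emph{has profile} $f\in\mathcal X$ if $f^t_{\eta^t}\to f$ locally uniformly and $K(f^t_{\eta^t})$ is bounded. Flat data have profile $0$.

Let $\p_1,\p_2,\dots$ be indeterminates, where $\p_n$ has weight $n$. In Section \ref{s:symbol} we attach to each local $g$, by an algebraic recipe, a \emph{symbol} $\hat g\in\R[[\p_2,\p_3,\dots]]$. It has no constant term, and it vanishes only if $g$ is constant. The distribution function of the KPZ fixed point with initial data $f$ is a Fredholm determinant \cite{MQR}. Inserting the times $T=(T_1,T_2,\dots)$ of the Kadomtsev--Petviashvili (KP) hierarchy into it gives a formal series $\tau_f(r;T)$, defined in \eqref{e:tau}. For a polynomial $\sP$ in the $\p_n$ without constant term, put
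$$\cU_\sP(f)=\frac12\int_\R\sP(\partial_{T_1},\partial_{T_2},\dots)\,\tau_f(r;T)\big|_{T=0}\,dr .$$

\begin{theorem}[Upper Bound and Limit]\label{t:upper}
Let $g$ be local and non-constant. Let $\sP$ be the homogeneous part of $\hat g$ of lowest weight, and let this weight be $k+1$.
\begin{enumerate}
\item[(i)] There is $C=C(g)$ such that $|P_tg(\eta)-\bar g(\frac12)|\le C K(f^t_\eta)^C\,t^{-k/3}$ for all $\eta$ and $t\ge1$.
\item[(ii)] If $\eta^t$ has profile $f$, then $\e^{-k}\big(P_tg(\eta^t)-\bar g(\frac12)\big)\to\cU_\sP(f)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Lower Bound]\label{t:lower}
If $\sP\in\R[\p_2,\p_3,\dots]$ is non-zero and homogeneous of positive weight, then $\cU_\sP(f)\ne0$ for some $f\in\mathcal X$.
\end{theorem}

Thus the local operators of dimension $k/3$ are indexed by the partitions of $k+1$ with no part equal to $1$. The density corresponds to $\p_2$, the current to $\p_3$, and the density gradient to $\p_2^2$. We record three consequences. Write $\check g(\eta)=g(\eta(-\,\cdot))$.

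\begin{corollary}[Stationary correlations]\label{c:stat}
Let $\eta_0\sim\nu$, let $g_1,g_2$ be local and non-constant, and put $k=k(\check g_1)+k(g_2)$. There is a continuous function $\Sigma$ such that
$$\sup_{x\in\Z}\Big|t^{k/3}\Cov\big(g_1(\eta_0),g_2(\eta_t(x+\cdot))\big)-\Sigma(xt^{-2/3})\Big|\to0 .$$
\end{corollary}

\begin{corollary}[Current correlation]\label{c:cur}
Let $\eta_0\sim\nu$. The correlation of the jumps across the bond $(0,1)$ at time lag $t$ satisfies
$$\mathsf c(t):=\Cov\big(\eta_0(1)(1-\eta_0(0)),\ \eta_t(0)(1-\eta_t(1))\big)\sim-\tfrac19\,2^{-8/3}\sigma_{\rm BR}^2\;t^{-4/3},$$
where $\sigma^2_{\rm BR}$ is the variance of the Baik--Rains distribution.
\end{corollary}

\begin{corollary}[Flat initial condition]\label{c:flat}
Let $\eta$ be alternating, and let $m_1$ be the mean of the GOE Tracy--Widom distribution. For every local $g$,
$$P_tg(\eta)=\bar g(\tfrac12)+\frac{m_1}{24}\,\bar g''(\tfrac12)\,t^{-2/3}+o(t^{-2/3}).$$
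\end{corollary}

\subsection{Background and Related Results}
Temporal correlations of the height have been studied since \cite{BGZ} for polymers \cite{Shen}, for random initial data \cite{BS}, and at large spatial separation \cite{CP}. These are statements on the KPZ scale. A local observable is a lattice derivative of the height, and its correlations cannot be read off from a scaling limit. The convergence theorems for the density correlation in \cite{BFP,LS}, for instance, hold after averaging in space. Local stationarity is quantified for LPP in \cite{BBS}, and the sharp decay of $\Var_\nu(P_tg)$ for a reversible conservative system was found in \cite{JLQY}. The decay in Corollary \ref{c:cur} was predicted in \cite{FS16}. The $t^{-2/3}$ correction to the growth velocity from flat data was predicted by Krug and Meakin \cite{KM}. We know of no earlier classification of the exponents of local observables in a KPZ model.

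Several of our tools have known origins. Lemma \ref{l:det} is a summed form of the formulae of Sch\"utz and R\'akos--Sch\"utz \cite{Sch,RS}. The polynomials $G_\kappa$ below are dual Grothendieck polynomials up to a change of variables; for their links with TASEP and LPP see \cite{MS,Y}. Encoding the initial condition by a random walk hitting time is due to Matetski, Quastel and Remenik \cite{MQR}, and a contour integral form appears in \cite{BLL}. Quastel and Remenik \cite{QR} discovered that the KP equation governs the fixed point. The parameters $s_j$ below are Miwa variables \cite{Miwa}, and their effect near criticality is that of \cite{BBP}.

\section{Outline of the proof and the key technical ingredients}
The event that $h_t$ lies above a given lattice path has a determinantal probability. Changing the path locally has the same effect as applying a polynomial in a family of commuting flows $\p_n$ and in two lattice shifts. Every local function is a combination of such events, summed over the global height. On the KPZ scale $\p_n$ has size $\e^n$. The sum over the height contributes a factor $\e^{-1}$ and removes $\p_1$. This explains both the exponents and their multiplicities.

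\noindent\textbf{Upper bound:} The main difficulty is the sum over the height. In the lower tail the Fredholm determinant is tiny, while the available bounds on its derivatives are huge. The higher flows are not Markovian, so positivity cannot be applied to them directly. We generate all flows by appending finitely many slow particles. The determinant is then a probability on a cube of parameters, and hence small there. Markov's inequality for polynomials transfers this smallness to the derivatives, losing only a power of the \emph{logarithm} of the crude bound. The rapid decay of Cauchy determinants makes that logarithm polynomial in $K$ and in the height.

\noindent\textbf{Lower bound:} We test $\cU_\sP$ on narrow wedges placed far apart. They decouple, and each flow acts by shifting their heights at speeds that form a Vandermonde matrix. A relation $\cU_\sP\equiv0$ would then give a constant coefficient differential equation for a Schwartz density, which is impossible.

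\subsection{Scope}
We treat only TASEP near density $1/2$. Corollary \ref{c:stat} does not assert that $\Sigma$ is non-zero for every pair of observables. The KP equations themselves are never used.

\subsection*{Organisation of the paper}
Section \ref{s:exact} contains the exact formulae and Section \ref{s:est} the estimates. Theorems \ref{t:upper} and \ref{t:lower} are proved in Sections \ref{s:upper} and \ref{s:lower}, and the remaining results in Section \ref{s:cons}. Two elementary lemmas are proved in Appendix \ref{s:app}. The symbol $\oint$ includes the factor $(2\pi i)^{-1}$.

\section{Exact Formulae for Local Observables}\label{s:exact}
\subsection{A determinant}
Call a height function \emph{finite} if its slope is $-1$ far to the left and $+1$ far to the right. Translate the plane so that it equals $|x|$ for large $|x|$. Number the particles from the right, and let $\mu_j(t)$ be the lead of particle $j$ over its position in the configuration $|x|$. Then $h_t(M-N)\ge M+N$ if and only if $\mu_N(t)\ge M$. We allow particle $j$ to jump at rate $a_j>0$, and write $\mu_j=\mu_j(0)$.

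\begin{lemma}\label{l:det}
For integers $\lambda_1\ge\dots\ge\lambda_N$, with the integral taken over a large circle,
$$\P(\mu_i(t)\ge\lambda_i\ \forall i\le N)=\prod_{i\le N}e^{-a_it}a_i^{\lambda_i-\mu_i}\ \det\bigg[\oint e^{t\zeta}\zeta^{\mu_j-\lambda_i}\frac{\prod_{k<i}(\zeta-a_k)}{\prod_{k\le j}(\zeta-a_k)}\,d\zeta\bigg]_{i,j\le N}.$$
\end{lemma}
\begin{proof}
Call the right side $F(\lambda)$, and let $\lambda^i$ be $\lambda$ with $\lambda_i$ lowered by one. Differentiating row by row gives $\partial_tF(\lambda)=\sum_ia_i(F(\lambda^i)-F(\lambda))$. The $i$th summand is $F(\lambda)$ with the integrand of row $i$ multiplied by $\zeta-a_i$. If $\lambda_i=\lambda_{i+1}$, this produces row $i+1$ and the summand vanishes. The left side obeys the same equation, summed over the remaining $i$, since the event can only be entered by filling one of these corners. Both sides grow at most exponentially in $\lambda$, so it suffices to compare them at $t=0$.

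If $\mu_l<\lambda_l$, then the entries with $i\le l\le j$ vanish by decay at infinity, and so does the determinant. If $\mu_l\ge\lambda_l$ for all $l$, the matrix is upper triangular with diagonal $a_i^{\mu_i-\lambda_i}$.
\end{proof}

\subsection{The Fredholm series}
For $x\equiv k$ mod $2$ put
$$e_{x,k}(z)=(1+z)^{(x+k)/2}(1-z)^{(x-k)/2}.$$
Along a simple random walk $B$, the function $e_{x,B_x}$ is a martingale when $x$ increases, and $1/e_{x,B_x}$ is a martingale when $x$ decreases. Let $h(0)=0$ and let $k<0$ be even. Start $B$ at $B_0=k$, and let $\sigma^+>0>\sigma^-$ be the points nearest to $0$ at which $B$ meets $h$. Define
$$\Psi^+_k(u)=\E\big[e_{\sigma^+,h(\sigma^+)}(u)\big],\qquad \Psi^-_k(w)=\E\big[1/e_{\sigma^-,h(\sigma^-)}(w)\big],$$
where the integrands are zero if there is no such point, and
\begin{equation}\label{e:C}
\cC_h(u,w)=\frac1{w-u}+\frac{2}{(1-u)(1+w)}\sum_{k<0\text{ even}}\Big[\frac{\Psi_k^+(u)}{e_{0,k}(w)}+e_{0,k}(u)\Psi^-_k(w)-\Psi^+_k(u)\Psi^-_k(w)\Big].
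\end{equation}
For finite $h$ this is a rational function. For even $R$ put $\Phi(z)=e^{tz/2}/e_{0,R}(z)$ and
\begin{equation}\label{e:m}
\m(du,dw)=\frac{\Phi(u)}{\Phi(w)}\,\cC_h(u,w)\,\frac{du\,dw}{(2\pi i)^2}.
\end{equation}
Here $u$ runs counterclockwise around $-1$ in the left half-plane, and $w$ runs clockwise around $1$ in the right half-plane. For a sequence $H$ of functions $H_d(u_1,w_1,\dots,u_d,w_d)$, define
$$\cT_\m[H]=\sum_{d\ge0}\frac{(-1)^d}{d!}\int H_d\,\det\Big[\frac1{w_i-u_j}\Big]_{i,j\le d}\ \prod_{l\le d}\m(du_l,dw_l).$$
Let $\cR=\R[\p_1,\p_2,\dots][\sA^{\pm1},\sB^{\pm1}]$ and $\sV=\sA\sB$. Elements of $\cR$, and the series $\mathsf E(s)=\exp(-\sum_n\p_ns^n/n)$, define such sequences by
$$\p_n=\sum_l(u_l^n-w_l^n),\qquad \mathsf E(s)=\prod_l\frac{1-su_l}{1-sw_l},\qquad \sA=\mathsf E(-1),\qquad \sB=\mathsf E(1)^{-1}.$$
The last two relations also give every element of $\cR$ an \emph{expansion} in $\R[[\p_1,\p_2,\dots]]$.

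A \emph{roof} is a height function $\gamma$ with slope $+1$ far to the left and $-1$ far to the right. It is obtained from a unique wedge $Y-|x-X|$ by removing a Young diagram $\kappa$ from the tip.

\begin{proposition}\label{p:exact}
There is a basis $([\gamma])$ of $\cR$, indexed by the roofs, such that $[\gamma-2]=\sV[\gamma]$, each expansion has constant term $1$, and the following holds. Let $h_0=h$ satisfy $h(0)=0$ and $h(x)+|x|\to\infty$ as $|x|\to\infty$, and let $R$ be even and large in terms of $\gamma$. In each statement, $\m$ is built from some finite $h^*\ge h$ that agrees with $h$ on $[-R/3,R/3]$.
\begin{enumerate}
\item[(a)] $\P(h_t\ge\gamma+R)=\cT_\m\big[[\gamma]\big]$, and $[\gamma]=1$ for $\gamma=-|x|$.
\item[(b)] If $s_1,\dots,s_m\ge1$ and the $w$-loop also encloses the points $1/s_j$, then
$$0\le\cT_\m[\mathsf E(s_1)\cdots\mathsf E(s_m)]\le\P(h_t(0)\ge R).$$
\end{enumerate}
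\end{proposition}

\begin{proof}
\textbf{Step 1: reduction to finite data.} Let $\Lambda$ be the wedge of $\gamma+R$; in (b) take $\Lambda=R-|x|$. Let $x_-<0<x_+$ be the points nearest to $0$ at which $h=\Lambda$. Since $h\le|x|$, we have $|x_\pm|\ge R/3$. Let $h^*$ equal $h$ on $[x_-,x_+]$ and rise with slope one on both sides. The process $\min(h_t,\Lambda)$ is autonomous, so we may replace $h$ by $h^*$. Translate the plane as before Lemma \ref{l:det}, and let $(M-N,M+N)$ be the tip of $\Lambda$. Then $h^*(x)=|x|$ for $x\le-N$, so $\mu_j=0$ for $j>N$.

In (a) we use $N'=N$ particles of rate one. In (b) we use $N'=N+m$ particles, the last $m$ with rates $(1+1/s_j)/2$. The event $\mu_{N'}(t)\ge M$ implies $\mu_N(t)\ge M$, so in (b) it suffices to identify the series with $\P(\mu_{N'}(t)\ge M)$.

Put $z=2\zeta-1$ and $z_k=2a_k-1$. In Lemma \ref{l:det} with $N'$ rows and $\lambda\equiv M$, multiply the integrand by $\psi(z)=\exp(\sum_nT_nz^n)$, a finite sum. Write the matrix as $A_++A_-$, the contributions of the poles $z_k$ and of the pole $-1$, and put $\tau[\psi]=\det(A_++A_-)/\det A_+$. The matrix $A_+$ is triangular with diagonal $e^{a_it}a_i^{\mu_i-M}\psi(z_i)$. Hence $\tau[1]=\P(\mu_{N'}(t)\ge M)$. For unit rates, $\tau[\psi]$ is the formula of Lemma \ref{l:det} with $\psi(z)/\psi(1)$ inserted.

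\textbf{Step 2: roofs are polynomials in the flows.} The event in (a) corresponds to $\lambda_i=M-\kappa_{N+1-i}$. Put $v=\zeta-1$, and use Andr\'eief's identity to write the determinant as an $N$-fold integral. Removing $\kappa$ multiplies the integrand by
$$\frac{\det[(1+v_l)^{\kappa_k}v_l^{N-k}]}{\det[v_l^{N-k}]}=\sum_{0\le n_k\le\kappa_k}\ \prod_k\binom{\kappa_k}{n_k}\ \det[\mathsf h_{n_i-i+j}(v)],$$
where $\mathsf h_n$ is the complete symmetric function. This symmetric function does not depend on $N$. It has constant term $1$, and its top degree part is the Schur function of $\kappa$. The power sums $\sum_lv_l^n$ are triangular linear combinations of the quantities $\sum_l(z_l^n-1)$, and these are produced by $\partial_{T_n}$. Therefore
$$\P(h_t\ge\gamma+R)=G_\kappa(\partial_{T_1},\partial_{T_2},\dots)\,\tau[\psi]\big|_{T=0},$$
where the polynomials $G_\kappa$ have constant term $1$ and form a basis of $\R[\p_1,\p_2,\dots]$. We define $[\gamma]=\sA^{-(X+Y)/2}\sB^{(X-Y)/2}G_\kappa$.

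\textbf{Step 3: a projection.} Let $\omega(z)=\prod_{k\le N'}(z-z_k)$. Let $\mathcal W$ be the span of the column functions $c_j=(1+z)^{\mu_j}/\prod_{k\le j}(z-z_k)$, $j\le N'$. For a walk moving right from $B_{-N}=k$, let $\Psi_k(u)$ be the expectation of $e_{x,B_x}(u)$ at the first $x$ with $B_x\ge h^*(x)$. Put
$$\cC(u,w)=\frac2{(1-u)(1+w)}\sum_{k\ge-N}\frac{\Psi_k(u)}{e_{-N,k}(w)},\qquad \Pi\varphi(u)=\oint\cC(u,w)\varphi(w)\,dw,$$
where $k\equiv N$ mod $2$. We claim that if $\omega\varphi$ is analytic inside the $w$-loop, then $\Pi\varphi$ lies in $\mathcal W$ and has the same principal parts as $\varphi$ inside the loop. We use the geometric series
\begin{equation}\label{e:geo}
\frac2{(1-u)(1+w)}\sum_{k=k_0,k_0+2,\dots}\frac{e_{x,k}(u)}{e_{x,k}(w)}=\frac{e_{x,k_0}(u)}{e_{x,k_0}(w)}\,\frac1{w-u}.
\end{equation}
The terms $k\ge N$ of $\cC$ sum to $(1-w)^N(1-u)^{-N}/(w-u)$. They contribute a function $q/\omega$ with $q$ a polynomial of degree less than $N'-N$, and this is a combination of the $c_j$ with $j>N$. A walk with $k<N$ first hits $h^*$ at the right end of a down-step, that is, at some particle $j\le N$. There $e_{x,B_x}(u)/(1-u)=\pm c_j(u)$. Hence $\Pi\varphi\in\mathcal W$.

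If every $\Psi_k$ is replaced by $e_{-N,k}$, then $\cC$ becomes $(1+w)^N(1+u)^{-N}/(w-u)$, which reproduces principal parts. By optional stopping, $e_{-N,k}-\Psi_k$ is a combination of the $e_{x,l}$ with $x$ large and $l\le x-2$. For these, $e_{x,l}(u)/(1-u)$ has no pole except at $-1$. This proves the claim.

\textbf{Step 4: the series.} Let $\tilde\Phi=\psi\,\omega\,e^{tz/2}(1+z)^{-M}$. Up to a common change of bases, $A_+$ and $A_-$ are the pairings $\oint\tilde\Phi\,q\,c/\omega$ around the $z_k$ and around $-1$, between polynomials $q$ of degree less than $N'$ and $c\in\mathcal W$. For $c\in\mathcal W$ put
$$\varphi_c(w)=\tilde\Phi(w)^{-1}\oint\frac{\tilde\Phi(u)c(u)}{u-w}\,du .$$
Since $q/\omega$ equals its own principal part, the $A_+$-pairing of $q$ with $\varphi_c$ equals the $A_-$-pairing of $q$ with $c$. By Step 3, $A_+^{-1}A_-$ is therefore the map $c\mapsto\Pi\varphi_c$. This is a finite rank integral operator on the $u$-loop, with kernel
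$$(u',u)\mapsto-\oint\frac{\cC(u',w)\,\tilde\Phi(u)}{\tilde\Phi(w)\,(w-u)}\,dw .$$
Its Fredholm expansion shows that $\tau[\psi]$ is the series $\cT[1]$ built from $\cC$ and $\tilde\Phi$.

\textbf{Step 5: cutting at the origin.} Walks with $k<-N$ never hit $h^*$. So for large $n$, by optional stopping, the sum defining $\cC$ is the sum of $2^{-n-N}e_{n,B_n}(u)/e_{-N,B_{-N}}(w)$ over all paths on $[-N,n]$ that reach $h^*$. Return to the original coordinates. This multiplies $\cC(u,w)$ and $\tilde\Phi(u)/\tilde\Phi(w)$ by reciprocal factors. Given $B_0=k$, the two halves of the path are independent walks. The values $k\ge0$ give $1/(w-u)$ by \eqref{e:geo}. For $k<0$, inclusion--exclusion over a hit on the right and a hit on the left gives \eqref{e:C}.

Finally, $\tilde\Phi$ is now proportional to $\psi\Phi/e_{X,Y}$ in case (a), and to $\psi\Phi\prod_j(1-s_jz)$ in case (b). The derivative $\partial_{T_n}$ inserts $\p_n$ into the series, and both statements follow.
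\end{proof}

\subsection{The symbol of a local function}\label{s:symbol}
Let $D=\sum c_\gamma[\gamma]\in\cR$ have constant term $\sum c_\gamma=0$. Put
\begin{equation}\label{e:gD}
\phi_D(h)=\sum_\gamma c_\gamma\one\{h\ge\gamma\},\qquad g_D=\sum_{R\in2\Z}\phi_D(h-R).
\end{equation}
The function $\phi_D$ depends on finitely many heights and vanishes when $|h(0)|$ is large. Hence $g_D$ is a local function of $\eta$. Since $\log\sV=2\sum_{n\text{ odd}}\p_n/n$, the relation $\sV=1$ amounts to
$$\p_1=-\p_3/3-\p_5/5-\cdots.$$
Let $\hat D\in\R[[\p_2,\p_3,\dots]]$ be the result of this substitution in the expansion of $D$.

\begin{lemma}\label{l:symbol}
Every local function is of the form $g_D$. The following are equivalent: $g_D$ is constant; $D\in(\sV-1)\cR$; $\hat D=0$.
\end{lemma}
\begin{proof}
The indicator that $h$ equals a given path $h'$ on a window is the product, over $x$ in the window, of $\one\{h(x)\ge h'(x)\}-\one\{h(x)\ge h'(x)+2\}$. Each product of such indicators is $\one\{h\ge\gamma\}$ for a roof $\gamma$. So every function of finitely many heights that vanishes for large $|h(0)|$ is a $\phi_D$. It determines $D$, as one sees by evaluating at a minimal $\gamma$ with $c_\gamma\neq0$. Taking $\phi_D=g\one\{h(0)=0\}$ proves the first claim.

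By telescoping, $g_{(\sV-1)[\gamma]}=1$. Conversely, let $g_D$ be constant. Subtracting a multiple of $\sV-1$, we may assume that $g_D=0$. Then $\sum_{R\ge0}\phi_D(h-R)$ vanishes for large $|h(0)|$, so it equals some $\phi_{D'}$, and $D=(1-\sV^{-1})D'$.

Lastly, $\cR/(\sV-1)=\R[\p_1,\p_2,\dots][\sB^{\pm1}]$. For each $n$, the substitution turns $\p_1,\dots,\p_n,\log\sB$ into linearly independent linear forms. So a non-zero element of this quotient has a non-zero image.
\end{proof}

The \emph{symbol} of $g=g_D$ is $\hat g=\hat D$. It is well defined and linear in $g$. Every polynomial $\sP\in\R[\p_2,\p_3,\dots]$ without constant term is the symbol of $g_\sP$.

\section{Estimates on the Fredholm Series}\label{s:est}
In this section $h(0)=0$, $h(x)\ge-K(\e^{-1}+\e|x|)$, $R=\e^{-3}-r/\e$ is even, $\e$ is small, and
\begin{equation}\label{e:range}
1\le K\le\e^{-1/400},\qquad |r|\le\e^{-1/100}.
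\end{equation}
Constants do not depend on $h,K,r,\e$. We write $U=u/\e$, $W=w/\e$ and $r_\pm=\max(\pm r,0)$.

\subsection{Contours and crude bounds}
We use two loops in the right half-plane, together with their negatives. The first is the circle
$$\Gamma_0=\{\re\ath z=\e\}=\{\re z=\tfrac12\tanh(2\e)(1+|z|^2)\}.$$
The second is provided by the next lemma, which is proved in Appendix \ref{s:app}.

\begin{lemma}\label{l:contour}
If $A\ge1$ and $A\e$ is small, there is a loop $\Gamma_1$ of bounded length and diameter that encloses $[2A\e,1]$, agrees near the origin with the boundary of $\{\re z\ge A\e,\ |\arg z|\le\pi/5\}$, and on which, with absolute constants,
$$\re z\ge A\e,\quad c|z|\le\re\ath z\le C|z|,\quad \log|1-z^2|\le-c|z|^2,\quad \re(z-\ath z)\ge c|z|^3-C(A\e)^3 .$$
On both $\Gamma_0$ and $\Gamma_1$ we have $|1-sz|\ge c$ for $1\le s\le(2A\e)^{-1}$.
\end{lemma}

Take $A=C_0K$ with $C_0$ a large constant. Split \eqref{e:m} according to the four terms of \eqref{e:C}. In each term, integrate a variable over $\pm\Gamma_1$ if it is the argument of a $\Psi^\pm$, and over $\pm\Gamma_0$ otherwise. Call the resulting complex measure $\m_h$. For finite $h$ it may replace $\m$ in Proposition \ref{p:exact}, by Cauchy's theorem, provided $s_j\le(2A\e)^{-1}$. Let $\m_h^\circ$ be its restriction to $|u|,|w|\le\frac12$. Define
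$$\|\m\|=\e^{-1}\int e^{(|U|^2+|W|^2)/4}\,d|\m|,\qquad \mathsf b=\exp\big(C_1(K^3+r_-^{3/2})-r_+\big).$$

\begin{lemma}\label{l:norm}
For a suitable $C_1$ we have $\|\m_h\|\le\mathsf b$. If $h^*\ge h$ agrees with $h$ on $[-t/8,t/8]$, then $\|\m_{h^*}-\m_h^\circ\|\le\mathsf b\,e^{-1/(4\e)}$.
\end{lemma}
\begin{proof}
We have $\log|e_{x,k}(z)|=\frac x2\log|1-z^2|+k\re\ath z$. So for $u\in-\Gamma_1$, $x\ge0$ and $C_0$ large,
$$\log|e_{x,h(x)}(u)|\le-cx|u|^2+CK(\e^{-1}+\e x)|u|\le CK|U|-5K\e^2x .$$
The martingale $e^{2\e B_x}/\cosh^x(2\e)$ shows that $\E[e^{-4K\e^2\sigma^+}]\le e^{2K+2\e k}$. Hence
\begin{equation}\label{e:psi}
|\Psi_k^+(u)|\le e^{CK|U|+2\e k},
\end{equation}
and the contribution of $\sigma^+\ge L\e^{-2}$ obeys this bound with an extra factor $e^{-L}$. The same holds for $\Psi^-_k$ on $\Gamma_1$. On $\Gamma_0$ we have $|1/e_{0,k}|=e^{-\e k}$. Thus each sum in \eqref{e:C} is at most $C\e^{-1}$, times a factor $e^{CK|U|}$ or $e^{CK|W|}$ for each variable on $\pm\Gamma_1$. The first term is at most $\e^{-1}$.

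Next, $\Phi(-z)=1/\Phi(z)$ and $-\log|\Phi(w)|=-\e^{-3}\re(w-\ath w)-r\e^{-1}\re\ath w$. This is at most
$$C-\tfrac34|W|^2-r\ \text{ on }\Gamma_0,\qquad -c|W|^3+CK^3+Cr_-|W|-r_+\ \text{ on }\Gamma_1 .$$
Young's inequality gives $\|\m_h\|\le\mathsf b$, even with $\frac12$ in place of $\frac14$ in the norm. So the part with $|u|$ or $|w|$ above $\frac12$ has norm at most $\mathsf b\,e^{-c\e^{-2}}$. Replacing $h$ by $h^*$ only affects the walks with $|\sigma^\pm|\ge t/8$, which corresponds to $L=1/(4\e)$.
\end{proof}

\begin{lemma}\label{l:cauchy}
Let $\m,\m'$ be supported in $\{\re U\le-\frac12,\ \re W\ge\frac12\}$ and have norms at most $\mathsf b$. Suppose that $|H_d|\le C_H^d\exp(\frac18\sum_l(|U_l|^2+|W_l|^2))$. Then the $d$th term of $\cT_\m[H]$ is at most $(C\mathsf b)^de^{-cd^{3/2}}$. Consequently, with $\mathcal M=\exp(C(K+|r|)^9)$,
$$|\cT_\m[H]|\le\mathcal M,\qquad |\cT_\m[H]-\cT_{\m'}[H]|\le\mathcal M\,\|\m-\m'\|/\mathsf b .$$
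If $\mathsf b\le1$, then $|\cT_\m[H]-H_0|\le C\mathsf b$. The constants depend on $C_H$.
\end{lemma}
\begin{proof}
We have $1/(W-U)=\sum_{n\ge0}\beta_n(U)\beta_n(-W)$ with $\beta_n(U)=\sqrt2(1+U)^n(1-U)^{-n-1}$. On the support,
$$|\beta_n(U)|\le\sqrt2\exp\Big(-\frac{n}{2(1+|U|^2)}\Big)\le\sqrt2\exp\Big(\frac{1+|U|^2}8-\frac{\sqrt n}2\Big).$$
By the Cauchy--Binet formula,
$$\Big|\det\Big[\frac1{W_i-U_j}\Big]\Big|\le C^d(d!)^2\,e^{\frac18\sum_l(|U_l|^2+|W_l|^2)}\sum_{n_1<\dots<n_d}e^{-\sum_i\sqrt{n_i}}.$$
Since $n_i\ge i-1$, the last sum is at most $C^de^{-cd^{3/2}}$, and this absorbs the factorials. To conclude, use $\sum_d(C\mathsf b)^de^{-cd^{3/2}}\le\exp(C(1+\log_+\mathsf b)^3)$, and replace one measure at a time to bound the difference.
\end{proof}

\subsection{From positivity to derivative bounds}
Fix $m$. For $S\in[-\e,(2A)^{-1}]^m$ put
$$G(S)=\cT_{\m_h^\circ}\big[\mathsf E(S_1/\e)\cdots\mathsf E(S_m/\e)\big].$$
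The next proposition is the key estimate.

\begin{proposition}\label{p:key}
For each multi-index $\alpha\ne0$,
$$\sup_{[-\e,\e]^m}|\partial^\alpha G|\le\mathcal E(K,r):=CK^C\exp\big(-cr_-^3-cr_+/K^3\big),$$
with constants depending only on $m$ and $\alpha$.
\end{proposition}

We need the following consequence of Markov's polynomial inequality, proved in Appendix \ref{s:app}.

\begin{lemma}\label{l:markov}
Given $m,\alpha,C_2$, there is $C$ with the following property. Let $n\ge C$ be an integer with $\e n^4\le1$. Suppose that $|\partial^\beta G|\le\delta e^nC_2^{|\beta|}(|\beta|!)^2$ on $[-\e,\e+n^{-2}]^m$ for all $\beta$, and that $|G|\le\delta$ on $[\e,\e+n^{-2}]^m$. Then $|\partial^\alpha G|\le C\delta n^{4|\alpha|}$ on $[-\e,\e]^m$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:key}]
The function inserted in $G$ is $H_d=\prod_{l,j}(1-S_jU_l)/(1-S_jW_l)$. On the support of $\m_h^\circ$ we have $|1-S_jW_l|\ge c$. Put $\Theta=1+\sum_l(|U_l|+|W_l|)$. Cauchy's estimate on a polydisc of radius $c/(2\Theta)$, together with $\Theta^{|\beta|}\le|\beta|!\,e^\Theta$, gives
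$$|\partial^\beta H_d|\le C^{|\beta|}(|\beta|!)^2\;C^de^{\Theta}\prod_l(1+|U_l|)^m .$$
By Lemma \ref{l:cauchy}, $|\partial^\beta G|\le\mathcal M C^{|\beta|}(|\beta|!)^2$ on the whole domain. If $r\ge2C_1K^3$, then $\mathsf b\le e^{-r/2}$. The last assertion of that lemma then gives $|\partial^\alpha G|\le Ce^{-r/2}$, as required.

Now let $r<2C_1K^3$. Since $h\le|x|$, monotonicity bounds $\P(h_t(0)\ge R)$ by the probability that the point-to-point passage time across a square of side $R/2$ is at most $t$. For $n\asymp t$, that passage time across a square of side $n$ is below $4n-xn^{1/3}$ with probability at most $Ce^{-cx^3}$ (\cite{LR}; see \cite[Theorem 4.1]{BGZ}). Hence
\begin{equation}\label{e:tail}
\P(h_t(0)\ge R)\le Ce^{-cr_-^3}.
\end{equation}
On $[\e,(2A)^{-1}]^m$, Lemmas \ref{l:norm} and \ref{l:cauchy} show that $G$ is within $\mathcal Me^{-1/(4\e)}\le e^{-1/(8\e)}$ of the series in Proposition \ref{p:exact}(b). So $|G|\le\delta:=Ce^{-cr_-^3}$ there. Apply Lemma \ref{l:markov} with $n=\lceil C(K+|r|)^9\rceil$, which is permitted by \eqref{e:range}.
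\end{proof}

\section{Upper Bound and Limit: Proof of Theorem \ref{t:upper}}\label{s:upper}
Put $K=K(f^t_\eta)$. If $K>\e^{-1/400}$ or $t$ is bounded, part (i) is trivial, so we exclude these cases.

\textbf{Step 1: choosing the representative.} Write $g=g_D$. In the ring of power series, $\sV-1$ is a unit times $\p_1+\p_3/3+\cdots$. So $D-\hat D=(\sV-1)Q$ for some series $Q$. Subtract from $D$ the product of $\sV-1$ with the truncation of $Q$ at weight $k$. This changes $g$ by a constant. We may therefore assume that $g=c_g+g_D$, where the expansion of $D$ is $\sP$ plus terms of higher weight.

Multiplying $D$ by $(\sA\sB^{-1})^l$ preserves this property and translates $g$ by $2l$ sites. Such a translation can be moved to $\eta$, where it changes $K$ by a bounded factor and leaves the profile unchanged. So we may also assume that $D$ contains only non-negative powers of $\sA$ and $\sB^{-1}$.

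\textbf{Step 2: discarding extreme heights.} By \eqref{e:gD},
$$P_tg-c_g=\sum_{R\in2\Z}\E\,\phi_D(h_t-R).$$
The $R$ that violate \eqref{e:range} contribute at most $C\,\P(|h_t(0)-\e^{-3}|\ge\e^{-1-1/100}-C)$. This is $O(\exp(-c\e^{-1/100}))$. Indeed, upward deviations are controlled by \eqref{e:tail}. Downward deviations are controlled by Proposition \ref{p:exact}(a) and the last assertion of Lemma \ref{l:cauchy}. For the remaining $R$, Proposition \ref{p:exact}(a) and Lemmas \ref{l:norm} and \ref{l:cauchy} give
$$\E\,\phi_D(h_t-R)=\cT_{\m_h^\circ}[D]+O(e^{-1/(8\e)}).$$

\textbf{Step 3: Taylor expansion.} The Taylor coefficients of $\mathsf E(s)$ generate $\R[\p_1,\p_2,\dots]$. So, for $m$ large, $D$ is a linear combination of derivatives of $\mathsf E(s_1)\cdots\mathsf E(s_m)$ at points of $\{-1,0,1\}^m$. Hence $\cT_{\m_h^\circ}[D]$ is the same combination of derivatives of $s\mapsto G(\e s)$. Expand each of them around $s=0$. The terms of order $\e^i$ add up to $\cT_{\m_h^\circ}$ applied to the weight $i$ part of the expansion of $D$. By Proposition \ref{p:key},
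\begin{equation}\label{e:taylor}
\cT_{\m_h^\circ}[D]=\cT_{\m_h^\circ}[\sP]+O\big(\e^{k+2}\mathcal E(K,r)\big),\qquad |\cT_{\m_h^\circ}[\sP]|\le\e^{k+1}\mathcal E(K,r).
\end{equation}
The values of $r$ are spaced by $2\e$. Summing gives $|P_tg-c_g|\le CK^C\e^k$. Under $\nu$, the variable $K$ has Gaussian tails uniformly in $t$, by Hoeffding's maximal inequality. Averaging over $\nu$ and letting $t\to\infty$ shows that $c_g=\bar g(\frac12)$. This proves (i).

\textbf{Step 4: the limit.} Let $\mathbf B$ be a Brownian motion with diffusivity $2$ started at $y>0$, and let $\sigma=\inf\{X\ge0:\mathbf B(X)\le f(X)\}$. Put
$$\Psi^f_y(U)=\E\big[e^{-U\mathbf B(\sigma)-U^2\sigma};\ \sigma<\infty\big],\qquad f^-(X)=f(-X),$$
$$\cC_f(U,W)=\frac1{W-U}+\int_0^\infty\Big[\Psi^f_y(U)e^{yW}+e^{-yU}\Psi^{f^-}_y(-W)-\Psi^f_y(U)\Psi^{f^-}_y(-W)\Big]dy .$$
Define
\begin{equation}\label{e:tau}
\m_f=e^{r(U-W)-(U^3-W^3)/3}\,\cC_f(U,W)\frac{dU\,dW}{(2\pi i)^2},\qquad \tau_f(r;T)=\cT_{\m_f}\Big[\exp\sum_nT_n\p_n\Big],
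\end{equation}
the latter as a formal power series in $T$. Contours are assigned to the four terms as before and are oriented upward. Here $\Gamma_0$ is replaced by the line $\re W=1$, and $\Gamma_1$ by the boundary of $\{\re W\ge A,\ |\arg W|\le\pi/5\}$, for any large $A$.

Let $\eta^t$ have profile $f$, and let $r$ converge. Locally uniformly, $\Phi(\e U)\to e^{rU-U^3/3}$, and $e_{x,k}(\e U)\to e^{-yU-XU^2}$ if $\e^2x/2\to X$ and $-\e k\to y$. For a fixed path $\mathbf B-y$, the time $\sigma$ is monotone in $y$, so it is continuous outside a countable set of $y$. Hence, for almost every $y$, Donsker's theorem gives convergence of the rescaled hitting times. With the tail bound after \eqref{e:psi}, we get $\Psi^+_k(\e U)\to\Psi^f_y(U)$, and similarly for $\Psi^-_k$.

The bounds in Lemmas \ref{l:norm} and \ref{l:cauchy} dominate the sums over $k$, the contour integrals and the series. Therefore
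$$\e^{-k-1}\cT_{\m_h^\circ}[\sP]\to\cT_{\m_f}[\sP]=\sP(\partial_T)\tau_f(r;0).$$
By \eqref{e:taylor}, dominated convergence applies to the Riemann sum in $r$. This proves (ii). \qed

\smallskip
Every $f\in\mathcal X$ is the profile of a sequence with $K\le K(f)+1$. So the limit inherits the bound
\begin{equation}\label{e:limbound}
|\sP(\partial_T)\tau_f(r;0)|\le\mathcal E(K(f),r).
\end{equation}
The same dominated convergence argument shows that $\cU_\sP(f_j)\to\cU_\sP(f)$ whenever $f_j\to f$ locally uniformly with $K(f_j)$ bounded.

\section{Lower Bound: Proof of Theorem \ref{t:lower}}\label{s:lower}
Let $\sP$ have weight $k+1$, and suppose that $\cU_\sP$ vanishes on $\mathcal X$. Let $d$ be the smallest number of factors in a monomial of $\sP$, and let $\sP_d$ be the part with $d$ factors. Fix $c_0=0$ and $c_1,\dots,c_k\in\R$. For large $L$ put $y_i=iL$, $0\le i\le k$. Let $f(y_i)=y_i^2+c_i$, and let $f=-\infty$ elsewhere. Constants may depend on the $c_i$.

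\textbf{Step 1: passing to narrow wedges.} For large $j$, the functions $f_j(X)=\max_i(f(y_i)-j|X-y_i|)$ lie in $\mathcal X$ and have $K(f_j)\le CL$. Their hitting times converge almost surely to that of $f$. By dominated convergence, \eqref{e:tau} makes sense for $f$, the bound \eqref{e:limbound} holds with $K=CL$, and $\cU_\sP(f)=0$.

\textbf{Step 2: the extended Airy kernel.} On $\bigoplus_iL^2(-\infty,f(y_i))$, let $\mathsf G$ have blocks $e^{(y_j-y_i)\partial^2}\one_{i<j}$. Since $\Psi^{f^-}=0$, optional stopping and inclusion--exclusion over the events $\{\mathbf B(y_i)\le f(y_i)\}$ give
$$\cC_f(U,W)=\sum_{i,j}\iint e^{Wb+W^2y_i}\,(I+\mathsf G)^{-1}_{ij}(b,b')\,e^{-Ub'-U^2y_j}\,db\,db' .$$
Put $\psi(Z)=\exp\sum_{n\ge2}T_nZ^n$. Performing the contour integrals in \eqref{e:tau} first turns it into the Fredholm series of $(I+\mathsf G)^{-1}\mathsf K$, where
$$\mathsf K_{ij}(b,b')=\iint\frac{\psi(U)}{\psi(W)}\,\frac{e^{-U^3/3-U^2y_i+(r-b)U}}{e^{-W^3/3-W^2y_j+(r-b')W}}\ \frac{dU\,dW}{(2\pi i)^2(W-U)} .$$
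Write $1/(W-U)=\int_0^\infty e^{-\lambda(W-U)}d\lambda$, and shift $U$ by $-y_i$ and $W$ by $-y_j$. Use the variable $\xi=y_i^2+r-b\in(r-c_i,\infty)$ on block $i$, and conjugate by $\psi(-y_i)e^{y_i^3/3-\xi y_i}$. With $\psi_i(Z)=\psi(Z-y_i)/\psi(-y_i)$, the kernel $\mathsf K_{ij}$ becomes the integral over $\lambda>0$ of
$$J_{ij}(\lambda)=e^{-\lambda(y_i-y_j)}\,\big(\psi_i(\partial)\Ai\big)(\xi+\lambda)\ \big(\psi_j(-\partial)^{-1}\Ai\big)(\xi'+\lambda).$$

For $i<j$, the integral of $J_{ij}$ over the whole line is the conjugated heat kernel $\mathsf G_{ij}$. At $T=0$ this is the standard identity behind the extended Airy kernel \cite{Joh}. Before the conjugation, each higher Taylor coefficient in $T$ of $\psi(U)/\psi(W)$ is divisible by $W-U$, so it contributes a total derivative in $\lambda$.

After the conjugation all blocks are trace class, and $\det(I+\mathsf G)=1$ by triangularity. We conclude that, as formal series in $T$,
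$$\tau_f(r;T)=\det(I-\mathsf L),\qquad \mathsf L_{ij}=\int_0^\infty J_{ij}\,d\lambda\quad(i\ge j),\qquad \mathsf L_{ij}=-\int_{-\infty}^0J_{ij}\,d\lambda\quad(i<j).$$

\textbf{Step 3: decoupling.} Put $T_n=L^{1-n}\bar T_n$. Coefficient by coefficient,
$$\log\psi_i(Z)=\theta_iZ+O(1/L),\qquad \theta_i=\sum_{n\ge2}n(-i)^{n-1}\bar T_n .$$
The off-diagonal blocks contain the factor $e^{-|\lambda||y_i-y_j|}$. Each $J_{ij}(\lambda)$ has rank one, so the usual bounds on the Airy function and its derivatives apply. They show that each Taylor coefficient of $\mathsf L$ in $\bar T$ is within $C(1+r_-)^Ce^{-r_+}/L$, in trace norm, of that of the block diagonal operator of Airy kernels shifted by $\theta_i$. The Taylor coefficients of the latter operator have trace norm at most $C(1+r_-)^C$, and the constant one at most $C(1+r_-)^{3/2}$. Let $F$ be the GUE Tracy--Widom distribution function. It follows that each Taylor coefficient in $\bar T$ of
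$$\tau_f-\prod_{i=0}^kF(r-c_i+\theta_i)$$
is at most $L^{-1}\exp\big(C(1+r_-)^{3/2}-r_+\big)$.

For fixed $C_3$, the integral of this error over $r\ge-C_3(\log L)^{1/3}$ tends to zero. If $C_3$ is large, the remaining $r$ are negligible by \eqref{e:limbound}. Also $\sP(\partial_T)=L^{k+1-d}(\sP_d(\partial_{\bar T})+O(1/L))$. Letting $L\to\infty$ in the identity $L^{d-k-1}\cU_\sP(f)=0$ gives
\begin{equation}\label{e:pde}
\int_\R Q(\partial_{c_1},\dots,\partial_{c_k})\,F(r)\prod_{i=1}^kF(r-c_i)\,dr=0\qquad\text{for all }c\in\R^k .
\end{equation}
Here $Q$ is obtained from $\sP_d$ by substituting $-n\sum_{i=1}^k(-i)^{n-1}\partial_{c_i}$ for $\p_n$, $2\le n\le k+1$. These $k$ linear forms are independent, by the Vandermonde determinant. So $Q\neq0$.

\textbf{Step 4: conclusion.} Apply $\partial_{c_1}\cdots\partial_{c_k}\sum_i\partial_{c_i}$ to \eqref{e:pde} and integrate by parts in $r$. This shows that $Q(\partial)$ annihilates $\int F'(r)\prod_iF'(r-c_i)\,dr$, which is a Schwartz probability density on $\R^k$. Its Fourier transform is non-zero near the origin, so the polynomial $Q$ vanishes identically. This is a contradiction. \qed

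\section{Proofs of Theorem \ref{t:main} and the Corollaries}\label{s:cons}
\begin{proof}[Proof of Theorem \ref{t:main}]
Let $k$ and $\sP$ be as in Theorem \ref{t:upper}. Under $\nu$, the function $f^t_\eta$ converges in law to a two-sided Brownian motion $\mathbf B$ with diffusivity $2$, and $K(f^t_\eta)$ has bounded moments. By Theorem \ref{t:upper},
$$\e^{-2k}\Var_\nu(P_tg)\to\E[\cU_\sP(\mathbf B)^2]<\infty .$$
By Theorem \ref{t:lower}, choose $f$ with $\cU_\sP(f)\ne0$. Condition $\mathbf B$ to stay within $1/n$ of $f$ on $[-n,n]$, an event of positive probability. As $n\to\infty$, the conditioned motion converges to $f$, and $K(\mathbf B)$ is tight. The continuity noted after \eqref{e:limbound} shows that $\P(\cU_\sP(\mathbf B)\neq0)>0$. So the limit is positive, and $k(g)=k$.

The weight $k+1$ part of the symbol therefore identifies $\cG_k/\cG_{k+1}$ with the homogeneous polynomials of weight $k+1$ in $\p_2,\p_3,\dots$. This space has dimension $p(k+1)-p(k)$.

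The moments of $K$ are also bounded under $\nu_{1/2+\e}$. Averaging Theorem \ref{t:upper}(i) gives $\bar g(\frac12+\e)-\bar g(\frac12)=O(\e^k)$ for $g\in\cG_k$. So the functional $\bar g'(\frac12)$ vanishes on $\cG_2$, which has codimension one in $\cG_1$. Hence $\cG_2$ is its kernel. In particular, $\cG_2$ contains $\mathsf j=\eta(0)(1-\eta(1))$, for which $\bar{\mathsf j}''=-2$. The same argument with $\bar g''(\frac12)$ identifies $\cG_3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:stat}]
The adjoint $P_t^*$ in $L^2(\nu)$ is the semigroup of the reflected process. The covariance equals $\Cov_\nu\big(P^*_{t/2}g_1,\ (P_{t/2}g_2)(\eta(x+\cdot))\big)$. Apply Theorem \ref{t:upper} at time $t/2$ to both factors, along any sequence for which $\frac12x(t/4)^{-2/3}\to X\in[-\infty,\infty]$. The two rescaled initial heights converge jointly to $-\mathbf B(-\,\cdot)$ and $\mathbf B(X+\cdot)-\mathbf B(X)$, which are understood to be independent when $X$ is infinite. By part (i), the rescaled product is uniformly integrable. So the rescaled covariance converges to a limit that depends only on $X$, and continuously. This gives uniform convergence.
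\end{proof}

\begin{proof}[Proof of Corollary \ref{c:cur}]
Both observables have exponent $2/3$, by the description of $\cG_2$ and $\cG_3$. So $t^{4/3}\mathsf c(t)$ converges to some constant $a$, by Corollary \ref{c:stat}. Let $V(t)$ be the variance of $h_t(0)/2$, the number of jumps across the bond. These jumps occur at rate $1/4$. The configuration just after a jump has law $\nu(\,\cdot\mid\eta(0)=0,\eta(1)=1)$. Hence
$$V(t)=\frac t4+2\int_0^t(t-s)\,\mathsf c(s)\,ds .$$
By the moment convergence in \cite{BFP}, $V(t)\sim2^{-8/3}\sigma_{\rm BR}^2t^{2/3}$. In particular $V'(\infty)=0$. Integrating $V''=2\mathsf c$ twice gives $t^{-2/3}V(t)\to-9a$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:flat}]
By Theorem \ref{t:upper}, $t^{2/3}(P_t\mathsf j-\frac14)$ converges to some constant $a$. Since $\partial_t\E h_t(0)=2P_t\mathsf j$, we get $\E h_t(0)=t/2+(6a+o(1))t^{1/3}$. On the other hand, $2^{-2/3}n^{-1/3}(X_n-4n)$ converges to the GOE Tracy--Widom law, with uniformly exponential tails (see \cite[Section 1.2 and Theorem 4.1]{BGZ}). Therefore $\E h_t(0)=t/2-(\frac12m_1+o(1))t^{1/3}$, and $a=-m_1/12$.

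For general $g$, the function $g-\frac12\bar g'(\frac12)(\eta(0)+\eta(1))+\frac12\bar g''(\frac12)\,\mathsf j$ lies in $\cG_3$. So it relaxes with error $O(t^{-1})$. Finally, $\E[\eta_t(0)+\eta_t(1)]=1$ by periodicity.
\end{proof}

\appendix
\section{Two Elementary Lemmas}\label{s:app}
\begin{proof}[Proof of Lemma \ref{l:contour}]
The right lobe of the lemniscate $|1-z^2|=1$ leaves the origin at angles $\pm\pi/4$ and encloses $(0,1]$. Parametrize it by $1-z^2=e^{i\theta}$. Then
$$\frac d{d\theta}\re(z-\ath z)=-\tfrac12\operatorname{Im}z ,$$
which is positive for $0<\theta<\pi$. By symmetry, $\re(z-\ath z)>0$ on the lobe, except at the origin. Near the origin, $z-\ath z=-z^3/3+O(z^5)$. So the same inequality holds there in the sectors $\pi/5\le|\arg z|\le\pi/4$.

We may thus push the lobe inward to a fixed loop with the following properties. It encloses $(0,1]$, it leaves the origin along the rays $\arg z=\pm\pi/5$, and elsewhere it satisfies $|1-z^2|<1$ and $\re(z-\ath z)>0$. Cut off its tip along $\re z=A\e$. The stated bounds hold near the origin by Taylor expansion, and on the rest of the loop by compactness. For the last claim, note that the point $1/s\in[2A\e,1]$ has distance at least $c/s$ from both loops.
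\end{proof}

\begin{proof}[Proof of Lemma \ref{l:markov}]
Let $Q$ be the Taylor polynomial of $G$ at $0$ of degree less than $n$. For $|\beta|\le|\alpha|$ and $n$ large, on the whole domain,
$$|\partial^\beta(G-Q)|\le\delta e^nC_2^n(n!)^2\,\frac{(2m/n^2)^{n-|\beta|}}{(n-|\beta|)!}\le\delta\Big(\frac{2emC_2}n\Big)^nn^{3|\alpha|}\le\delta .$$
So $|Q|\le2\delta$ on a cube of side $n^{-2}$ with a corner at $(\e,\dots,\e)$. Markov's inequality states that $\max|q'|\le2n^2\ell^{-1}\max|q|$ for a polynomial $q$ of degree at most $n$ on an interval of length $\ell$. It gives $|\partial^\beta Q|\le2\delta(2n^4)^{|\beta|}$ at that corner, for every $\beta$. Expanding $\partial^\alpha Q$ around the corner, we obtain $|\partial^\alpha Q|\le2\delta(2n^4)^{|\alpha|}e^{4m\e n^4}$ on $[-\e,\e]^m$.
\end{proof}

\end{document}
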